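# Bulk diffusion with unbounded site disorder and without mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the quenched hydrodynamic limit of the exclusion process with random site energies, in every dimension, for every stationary ergodic field with $\mathbb Ee^{4|\alpha_0|}<\infty$ and every i.i.d. field with $\mathbb Ee^{|\alpha_0|}<\infty$. Quastel's theorem required a bounded field with a quantitative mixing condition, and he posed the unbounded case as a problem. The proof uses an exact gradient identity and a maximum principle. It needs no uniform spectral gap.

## 1. The result

Let $\alpha=(\alpha_x)_{x\in\mathbb Z^d}$ be a real stationary ergodic field with law $\mathbb P$, and put $w_x=e^{\alpha_x}$. A bond $b=(x,y)$, $y=x+e_i$, carries $c_b=c_i(\alpha_x,\alpha_y)$, where the $c_i$ are Borel functions satisfying
$$C_0^{-1}\min(w_x,w_y)\le c_b\le C_0\max(w_x,w_y).\tag{1}$$
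Restrict $\alpha$ to $\{0,\dots,N-1\}^d$, viewed as a torus. A particle at an endpoint $u$ of $b$ jumps across $b$ at rate $N^2c_b/w_u$ if the other endpoint is empty. The choice $c_b=w_x+w_y$ gives the rates $1+e^{\alpha_y-\alpha_x}$ of [Q], and $c_b=\min(w_x,w_y)$ gives the Metropolis rates. The empirical measure is $\pi^N_t=N^{-d}\sum_x\eta_x(t)\delta_{x/N}$.

For $z=e^\lambda$, let $\mu_\lambda$ be the product measure with occupation probabilities $p_x=1-q_x=zw_x/(1+zw_x)$. Write $E_\lambda$ for its expectation and $\mathbf E_\lambda=\mathbb EE_\lambda$. Put $m(\lambda)=\mathbb Ep_0$, with inverse $\lambda(\rho)$, and
$$\chi(\lambda)=\mathbb Ep_0q_0,\qquad \kappa_b=zc_bq_xq_y,\qquad \partial_bF=F(\eta^{01})-F(\eta^{10}),$$
where the superscript prescribes $(\eta_x,\eta_y)$. For a bounded local function $g(\alpha,\eta)$, let $\Gamma_g$ be the formal sum $\sum_x\tau_xg$. With $b_i=(0,e_i)$, define symmetric matrices by
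$$\beta\cdot\sigma(\lambda)\beta=\inf_g\sum_i\mathbf E_\lambda\big[\kappa_{b_i}(\beta_i+\partial_{b_i}\Gamma_g)^2\big],\qquad D(m(\lambda))=\frac{\sigma(\lambda)}{\chi(\lambda)}.\tag{2}$$
This is formula (2.12) of [Q] when $c_b=2(w_x+w_y)$, that is, when the generator there is summed over ordered pairs.

A *weak solution* of $\partial_t\rho=\nabla\cdot(D(\rho)\nabla\rho)$ is a $[0,1]$-valued $\rho\in L^2(0,T;H^1(\mathbb T^d))$ such that, for all smooth $H$ and $t\le T$,
$$\int(\rho_t-\rho_0)H=-\int_0^t\!\!\int\nabla H\cdot D(\rho)\nabla\rho .\tag{3}$$

**Theorem.** *Let $d\ge1$, and assume one of the following:*

* **(a)** *$\alpha$ is stationary and ergodic, and $\mathbb Ee^{4|\alpha_0|}<\infty$;*
* **(b)** *$\alpha$ is i.i.d., and $\mathbb Ee^{|\alpha_0|}<\infty$.*

*Then:*

1. *$D$ extends to a continuous positive definite function on $[0,1]$. With the infimum over bounded local $U(\alpha)$,*
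$$\beta\cdot D(0)\beta=\frac1{\mathbb Ew_0}\inf_U\sum_i\mathbb E\big[c_{b_i}(\beta_i+\tau_{e_i}U-U)^2\big].$$
*The same formula gives $D(1)$ if $w_0$ and $c_b$ are replaced by $1/w_0$ and $\tilde c_b=c_b/(w_xw_y)$.*
2. *Every measurable $\rho_0:\mathbb T^d\to[0,1]$ is the initial value of exactly one weak solution $\rho$. It satisfies $\iint|\nabla\rho|^2/(\rho(1-\rho))<\infty$.*
3. *For almost every $\alpha$ the following holds. For every $\rho_0$, all initial laws with $\pi_0^N\to\rho_0\,d\theta$ in probability, and every continuous $H$,*
$$\sup_{t\le T}\Big|\int H\,d\pi^N_t-\int H\rho_t\,d\theta\Big|\to0\quad\text{in probability.}$$

### Previous results and what is new

Faggionato and Martinelli [FM] proved the limit for bounded i.i.d. fields in $d\ge3$, assuming uniqueness for the equation. Mourragui and Orlandi [MO] added reservoirs, for the same fields and dimensions. Quastel [Q, Theorem 1] treated all dimensions, for bounded fields whose spatial averages converge at the central limit rate in $L^\gamma$, with $\gamma\ge\max\{4,2(d+2)/d^2\}$. To my knowledge this is still the best result for the model. Later work covers general ergodic environments with *symmetric* rates, where duality is available [F], and quantitative non-gradient theory with *bond* disorder [FGW]. In both settings the invariant measures are homogeneous.

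The theorem removes the mixing condition entirely, which is new even for bounded fields. It also allows unbounded fields, the problem posed at the end of [Q, §2]. For example, it covers every stationary ergodic Gaussian field, including the lattice free field in $d\geq3$.

I do not claim that the exponent 4 is optimal. Condition (b) is sharp for the class (1). To see this, take $d=1$, Metropolis rates, and $\mathbb Ee^{|\alpha_0|}=\infty$. Then $\kappa=\kappa_{b_1}\le\min(p_0,q_0)$, so $\mathbb E\kappa^{-1}=\infty$. For $k=\min(\kappa^{-1},R)$, the mean ergodic theorem shows that $k/\mathbb Ek$ is an $L^2$ limit of functions $1+\tau_1U-U$. Taking $g=U\eta_0$ in (2) gives $\sigma\le1/\mathbb Ek$ for every $R$, hence $\sigma\equiv0$.

### Method

We follow Varadhan's non-gradient scheme [V, KL], with two new ingredients.

* The current times an explicit weight is *exactly* a gradient, for every realization of the field (§2). This avoids the disorder fluctuations that required $d\ge3$ in [FM] and mixing in [Q].
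* Closed forms are controlled by an $L^1$–$L^\infty$ duality (§3). The $L^1$ bound comes from the ergodic theorem and the $L^\infty$ bound from the basic coupling. This replaces the spectral gap.

Recall that the basic coupling [L, Ch. VIII] preserves order and never increases the number of discrepancies. In particular, two configurations that differ by one extra particle do so at all times.

## 2. An exact gradient identity

We identify $\eta$ with its set of occupied sites, and write $\operatorname{Av}$ for an average. For $b=(x,y)$ put
$$j_b=c_b\Big(\frac{\eta_x(1-\eta_y)}{w_x}-\frac{\eta_y(1-\eta_x)}{w_y}\Big),\qquad r_b=|j_b|.$$
The generator is $N^2L$, where $L=\sum_bj_b\partial_b$. Call a function *$b$-free* if it does not depend on $\eta_x,\eta_y$. For $b$-free $v$,
$$E_\lambda[j_bvF]=-\kappa_bE_\lambda[v\,\partial_bF],\qquad E_\lambda[r_bv]=2\kappa_bE_\lambda v.\tag{4}$$
Thus $\mu_\lambda$ is reversible, with Dirichlet form $\mathcal D(F)=\sum_b\kappa_bE_\lambda(\partial_bF)^2$. By (1), $\kappa_b\le C_0$.

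Write $Q_I=\prod_{u\in I}q_u$. A law $\nu$ is *$A$-regular* if, for each $x$, the conditional odds of $\eta_x=1$ given the other sites lie in $[e^{-A}w_x,e^Aw_x]$. Such a law lies stochastically between $\mu_{-A}$ and $\mu_A$. With $Q$ evaluated at $\lambda=-A$, it satisfies
$$\nu(\eta\cap I=\emptyset)\le Q_I,\qquad \nu(\eta\cap I=\{x\})\le e^Aw_xQ_I.\tag{5}$$

We use interval notation along self-avoiding paths and along coordinate circles of the torus. For an interval $I=[y,y']$ with at least two sites, put
$$\Theta_\lambda(I)=w_yw_{y'}Q_{(y,y')}\sum_{b\subset I}c_b^{-1}.$$
A *seam bond* of the torus joins coordinate $N-1$ to coordinate $0$.

**Lemma 1.** *For every finite self-avoiding path $\gamma$, $\mathbb E\sum_{I\subset\gamma}\Theta_\lambda(I)\le C_\lambda|\gamma|$. In particular, $\mathbb E\sum_{n\ge1}\Theta_\lambda([0,ne_i])<\infty$. Almost surely, the sum of $\Theta_\lambda(I)$ over all coordinate intervals of the torus that contain a seam bond is $o(N^d)$.*

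*Proof.* By (1),
$$\Theta_\lambda(I)\le2C_0\sum_{x\in I}w_yw_{y'}w_x^{-1}Q_{(y,y')}.$$

*Case (a).* Put $M_x=e^{|\alpha_x|}$. We have $w/p\le CM$, $1/p\le CM$ and $q/(wp)\le CM^2$. The summand is therefore at most $CM_yM_x^2M_{y'}\,\mu_\lambda(\eta\cap I=\{y,x,y'\})$, also when $x$ is an endpoint. Moreover, $M_yM_x^2M_{y'}\le M_y^4+M_x^4+M_{y'}^4$.

In any configuration, a site lies in at most five intervals that have occupied endpoints and at most three particles. Hence the sum over $\gamma$ is at most $C\sum_{x\in\gamma}M_x^4$, and the seam sum on a circle is at most $C$ times the maximum of $M^4$ on that circle. For any $R$, the sum of these maxima in a given direction is at most $RN^{d-1}+\sum_xM_x^41\{M_x^4>R\}$. The ergodic theorem finishes this case.

*Case (b).* Independence gives $\mathbb E\Theta_\lambda(I)\le C|I|(\mathbb Eq_0)^{|I|}$, which proves the first claim. By Borel–Cantelli it also disposes of intervals with more than $N/2$ sites.

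The remaining seam sums on the $N^{d-1}$ parallel circles are independent. Each is stochastically dominated by the integrable variable $X=\sum_{I\supset b_i}\Theta_\lambda(I)$, summed along the infinite line. Integrability gives
$$\sum_NN^{d-1}\mathbb P(X>N^d)+\sum_NN^{-d-1}\mathbb E\min(X,N^d)^2<\infty.$$
Truncate at $N^d$ and apply Chebyshev's inequality and Borel–Cantelli. ∎

Fix a direction $i$ and write $x+1$ for $x+e_i$. The weights of the runs of holes on the two sides of $x$ are
$$a_x=\sum_{y<x}w_y1\{[y,x)\text{ empty}\},\qquad a'_x=\sum_{y>x}w_y1\{(x,y]\text{ empty}\}.$$
For $b=(x,x+1)$ define
$$V_b=\frac{(w_x+a_x)(w_{x+1}+a'_{x+1})}{c_b}=\frac1{c_b}\sum_{I=[y,y']\supset b}w_yw_{y'}1\{I\setminus b\text{ empty}\},\tag{6}$$
$$h_x=\eta_x\frac{a_xa_x'}{w_x}-(1-\eta_x)(w_x+a_x+a'_x).$$
Then $V_b$ is $b$-free, and
$$\boxed{\,j_bV_b=h_x-h_{x+1}.\,}\tag{7}$$
Indeed, for occupations $10$ both sides equal $a'_x+a_xa'_x/w_x$. The case $01$ is symmetric, and both sides vanish for $00$ and $11$.

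On the torus, set $V_b=0$ if the circle through $b$ has no particle outside $b$. Set $h_x=0$ if the circle has fewer than two particles. Then $V_b$ is still $b$-free and (7) holds for every configuration.

Since $zw_uq_u=p_u$, telescoping gives
$$\sum_{u\le y}w_uQ_{[u,y]}\le1/z.\tag{8}$$
On $\mathbb Z^d$ equality holds almost surely, because $\prod q_u=0$ along half-lines by Poincaré recurrence. So $E_\lambda a_x=E_\lambda a_x'=1/z$, and by independence
$$E_\lambda h_x=-e^{-\lambda}.\tag{9}$$

The last expression in (6) also defines $V^\gamma_b$ along any finite self-avoiding path $\gamma$. In each of these settings, let $V_{b,J}$ be the part of the sum with $I\supset J$, where $J\supset b$ is an interval. Expand its square and order the two left endpoints and the two right endpoints, at the cost of a factor 4. Summing over the outer endpoints by (8) gives
$$\kappa_bE_\lambda V_{b,J}^2\le\frac4z\sum_{[y,y']\supset J}c_b^{-1}w_yw_{y'}Q_{(y,y')}.\tag{10}$$
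On a circle the left and right runs are disjoint whenever $V_b\neq0$, so this computation is valid there too. For $A$-regular $\nu$, the same computation and (5) bound $E_\nu[r_bV_{b,J}^2]$ by $C_A$ times the right side of (10) at $\lambda=-A$.

**Lemma 2.** *There are bounded local functions $V^R,h^R$, with $r_b(V_b^R)^2$ bounded, such that*
$$\Delta_x^R=r_b(V_b-V_b^R)^2+|h_x-h_x^R|+r_b1\{|\alpha_x|\vee|\alpha_{x+1}|>R\}$$
*satisfies $\sup_{|\lambda|\le A}\mathbf E_\lambda\Delta^R_0\to0$ as $R\to\infty$. Almost surely, on the torus,*
$$\lim_{R\to\infty}\limsup_{N\to\infty}\ \sup_{\nu\ A\text{-regular}}\operatorname{Av}_xE_\nu\Delta_x^R=0.$$

*Proof.* Stop the sums $a_x,a'_x$ just before the first $y$ with $|y-x|>R$ or $|\alpha_y|>R$. Use the stopped sums to define $V_b^R$ and $h_x^R$. Set $V^R_b=0$ if $|\alpha|>R$ somewhere on $b$, and $h_x^R=0$ if $|\alpha_x|>R$.

The omitted part of $V_b$ is bounded by at most two terms $V_{b,J}$, where $J$ has more than $R$ sites or contains a site with $|\alpha|>R$. By (10), the total contribution is at most $C_A\sum\Theta_{-A}(I)$, summed over intervals of this kind. Lemma 1 handles those that cross the seam. The ergodic theorem and dominated convergence handle the others.

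By (5) and (8), the omitted part of $h_x$ has absolute mean at most $C_A(Q_{I_-}+Q_{I_+}+1\{|\alpha_x|>R\})$, where $I_\pm$ are the retained ranges of summation. This is a bounded local function of $\alpha$ that tends to zero almost surely.

On a circle with at most one particle outside $b$, the additional error is at most $C_R$. On such a circle, the $\ell$ sites on one side of $b$ are empty, for any fixed $\ell$. By (5), the averaged probability of this event vanishes as $N\to\infty$ and then $\ell\to\infty$.

For the last term of $\Delta^R$, use $E_\nu r_b\le2e^Ac_b$, (1), and $\mathbb Ee^{|\alpha_0|}<\infty$. ∎

## 3. Closed forms

Fix $\lambda$. The annealed law $\mathbf P_\lambda$ is ergodic, being a factor of the product of $\mathbb P$ and an i.i.d. field.

A *form* is a family $\omega=(\omega_i(\alpha,\eta))_{i\le d}$ in which $\omega_i$ is $b_i$-free. Write $\omega_b=\tau_x\omega_i$ for $b=(x,x+e_i)$. Let $\mathcal H$ be the Hilbert space of forms with
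$$\langle\omega,\omega'\rangle=\sum_i\mathbf E_\lambda[\kappa_{b_i}\omega_i\omega_i'].$$
It contains the constants $\beta\in\mathbb R^d$ and the forms $\partial\Gamma_g$. By (10) and Lemma 1, it also contains the form $V^i$ whose $i$-th component is $V_{b_i}$ and whose other components vanish.

Let $\mathcal E$ be the closure of $\{\partial\Gamma_g\}$, and let $\psi_\beta$ be the projection of $\beta$ onto $\mathcal E^\perp$. By (2), $\langle\psi_\beta,\beta'\rangle=\beta'\cdot\sigma\beta$.

A finite family of $b$-free functions $\zeta_b$ defines a form $[\zeta]_i=\sum_x\tau_{-x}\zeta_{(x,x+e_i)}$. It satisfies $\langle[\zeta],\omega\rangle=\sum_b\mathbf E_\lambda[\kappa_b\zeta_b\omega_b]$. For example, $\partial\Gamma_g=[\partial g]$. Let $\mathcal Z$ consist of the forms $[\zeta]$ with $\zeta_b$ bounded and local and $\sum_bj_b\zeta_b\equiv0$. This space does not depend on $\lambda$. By (4), it is orthogonal to every $\beta+\partial\Gamma_g$. Call $\omega$ *closed* if $\omega\perp\mathcal Z$.

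A closed form has zero signed sum along every closed sequence of particle jumps. To see this, fix such a sequence in a box $\Lambda$. Let $n_b(\xi)$ be its signed number of jumps across $b$ made while the configuration on $\Lambda\setminus b$ is $\xi$. Set
$$\zeta_b=\varphi(\alpha,\eta_{\Lambda^c})\frac{n_b(\eta_{\Lambda\setminus b})}{\kappa_b\,\mu_\lambda(\eta_{\Lambda\setminus b})},$$
where $\varphi$ is bounded, local, and vanishes unless $|\alpha|\le R$ on $\Lambda$. By (4), $[\zeta]\in\mathcal Z$. The pairing $\langle[\zeta],\omega\rangle$ is the expectation of $\varphi$ times the signed sum, so that sum vanishes almost surely.

Consequently, for $x,y\in\eta$, we may define $u(x,y)$ as the signed sum of $\omega$ along any sequence of jumps from $\eta\setminus y$ to $\eta\setminus x$. It is translation covariant, and $u(x,y)+u(y,y')=u(x,y')$. Define the *slope* of $\omega$ by
$$s_i(\omega)=z\langle V^i,\omega\rangle .$$

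We use the following elementary fact.

**(C)** *Suppose $U(x+y)=U(x)+\tau_xU(y)$ over an ergodic $\mathbb Z^d$-action, and $U(ne_i)/n\to S_i$ in probability for each $i$. Then $S$ is deterministic, and $(U(x)-S\cdot x)/|x|\to0$ in probability as $|x|\to\infty$.*

Indeed, $\tau_yU(ne_i)-U(ne_i)=\tau_{ne_i}U(y)-U(y)$ is tight, so $S_i$ is invariant. Also, $U(x)$ is a sum of translates of the $d$ variables $U(x_ie_i)$.

**Lemma 3.** *We have $s(\beta+\partial\Gamma_g)=\beta$. If $\omega$ is closed and $s(\omega)=0$, then, with $\Lambda_K=[-K,K]^d\cap\mathbb Z^d$,*
$$\varrho_K(\omega):=K^{-1}\max_{x,y\in\Lambda_K}\mathbf E_\lambda\big[\eta_x\eta_y|u(x,y)|\big]\to0.$$

*Proof.* Let $\omega$ be closed. If $b$ lies between consecutive particles $y<y'$ of a path $\gamma$, put $\hat\omega_b=\omega_b(\eta\setminus\{y,y'\})$. Put $\hat\omega_b=0$ if there is no such pair. Moving one particle through the gap shows that $u(y,y')=\sum_{b\subset[y,y']}\pm\hat\omega_b$. The pair $y,y'$ is consecutive with probability $z^2w_yw_{y'}Q_{[y,y']}$, so (6) gives
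$$E_\lambda\hat\omega_b=z\kappa_bE_\lambda[V_b^\gamma\omega_b].\tag{11}$$
This identity holds equally for any nonnegative $b$-free function in place of $\omega_b$.

Let $P(x)$ be the first particle among $x,x+e_1,x+2e_1,\dots$, and put $U(x)=u(P(0),P(x))$. Take $\gamma$ to be the $i$-th axis. Then $U(ne_i)$ differs from $\sum_{b\subset[0,ne_i]}\hat\omega_b$ by two boundary terms whose laws do not depend on $n$. By Birkhoff's theorem, (C) applies, and (11) identifies $S=s(\omega)$. For $\omega=\beta+\partial\Gamma_g$, the difference $u(x,y)-\beta\cdot(y-x)$ is bounded. This proves the first claim.

If $s(\omega)=0$, we obtain $\eta_0\eta_xu(0,x)/|x|\to0$ in probability. Let $\gamma$ be a shortest path from $0$ to $x$. By (11), Cauchy–Schwarz, (10) and Lemma 1,
$$\mathbf E_\lambda\big[\eta_0\eta_x(|u(0,x)|-R|\gamma|)_+\big]\le z\sum_{b\subset\gamma}\mathbf E_\lambda\big[\kappa_bV_b^\gamma|\omega_b|1_{|\omega_b|>R}\big]\le C|\gamma|\,\|\omega1_{|\omega|>R}\|.$$
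So the family is uniformly integrable, and the convergence holds in $L^1$. ∎

Let $\Lambda=\Lambda_K$. Let $n$ be the number of particles in $\Lambda$, and $\mathsf p$ its law under $\mu_\lambda$. For $\delta>0$, let $\mathcal G$ be the event, determined by $(\alpha,n)$, that
$$\sum_{x\in\Lambda}p_xq_x\ge\tfrac12\chi|\Lambda|,\qquad \mathsf p(n)\ge|\Lambda|^{-2},\qquad \mathsf p(n)\ge\delta\,\mathsf p(n-1).$$
Summing $\mathsf p$ over the excluded values of $n$ and using the ergodic theorem gives $\mathbf P_\lambda(\mathcal G^c)\le\delta+o(1)$. Write $\eta^{xy}$ for $\eta$ with the occupations of $x$ and $y$ exchanged.

**Lemma 4.** *Let $W,F$ be functions on $\{0,1\}^\Lambda$. Suppose that $E_\lambda[W|n]=0$ and that changing one site changes $W$ by at most $B$. Then on $\mathcal G$, for large $K$,*
$$\big|E_\lambda[WF|n]\big|\le\frac{C_\delta B}{|\Lambda|}\sum_{x,y\in\Lambda}p_yE_\lambda\big[\eta_x(1-\eta_y)|F(\eta^{xy})-F(\eta)|\,\big|\,n\big].$$

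*Proof.* Take independent $\eta,\eta'$ with law $\mu_\lambda(\cdot|n)$. Then $E_\lambda[WF|n]=E[(W(\eta)-W(\eta'))F(\eta)]$. Condition on $\eta\cap\eta'$ and on the symmetric difference $\mathcal A$, of size $2k$. The weight $\prod_\eta w\prod_{\eta'}w$ is now constant, so $\eta\cap\mathcal A$ is a *uniform* $k$-subset of $\mathcal A$. As a function of this subset, $\tilde W=W(\eta)-W(\eta')$ has mean zero and changes by at most $4B$ under an exchange.

Let $\mathcal B$ be the generator that exchanges each particle–hole pair of $\mathcal A$ at rate $1/(2k)$. We use path coupling [BD]. For two subsets $S\cup x$ and $S\cup y$, pair the moves as follows:

* $x\to v$ with $y\to v$, for common holes $v$;
* $v\to y$ with $v\to x$, for $v\in S$;
* each move from $S$ to a common hole with itself.

Leave $x\to y$ and $y\to x$ unpaired. The subsets stay adjacent until they merge, which happens at rate $(2(k-1)+2)/(2k)=1$. Hence $(-\mathcal B)^{-1}\tilde W$ also changes by at most $4B$ under an exchange. Summation by parts gives
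$$\big|E_\lambda[WF|n]\big|\le2B\,E\Big[|\mathcal A|^{-1}\sum_{x\in\eta\setminus\eta',\ y\in\eta'\setminus\eta}|F(\eta^{xy})-F(\eta)|\Big].$$

It remains to show that $E[\eta'_y/|\mathcal A|\mid\eta]\le C_\delta p_y/|\Lambda|$ for every $\eta$ and $y\notin\eta$. First,
$$\mu_\lambda(\eta_y'=1|n)\le p_y\frac{\mathsf p(n)+\mathsf p(n-1)}{\mathsf p(n)}\le(1+\delta^{-1})p_y.$$
This handles the event $|\mathcal A|\ge\chi|\Lambda|/4$. Second, under the unconditioned product law, $\eta'$ disagrees with $\eta$ at each $x$ independently, with probability at least $p_xq_x$. Chernoff's bound and $\mathsf p(n)\ge|\Lambda|^{-2}$ give
$$P\big(\eta'_y=1,\ |\mathcal A|<\chi|\Lambda|/4\mid\eta\big)\le|\Lambda|^2p_ye^{-c|\Lambda|}.\qquad∎$$

**Proposition 5.** *If $\omega$ is closed and $s(\omega)=0$, then $\langle\psi_\beta,\omega\rangle=0$ for every $\beta$.*

*Proof.* Put $\varepsilon=(\varrho_K(\omega)+1/K)^{1/4}$, which tends to $0$, and put $\gamma=(\varepsilon K)^{-2}$. Let $\ell(\eta)=\sum_{x\in\Lambda}(\beta\cdot x)\eta_x$. Let $L_\Lambda$ and $\mathcal D_\Lambda$ use only the bonds inside $\Lambda$. Define
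$$G=\gamma(\gamma-L_\Lambda)^{-1}\ell,\qquad W=\ell-G.$$
Then $-L_\Lambda G=\gamma W$ and $E_\lambda[W|n]=0$.

The value $G(\eta)$ is the mean of $\ell$ at an exponential time, for the process started from $\eta$. By the basic coupling, changing one site changes $G$, and hence $W$, by at most $CK$. Also
$$\mathcal D_\Lambda(G)+\mathcal D_\Lambda(W)+2\gamma E_\lambda W^2=\mathcal D_\Lambda(\ell)\le C|\Lambda|.\tag{12}$$
So the forms $\xi^K=|\Lambda|^{-1}[(\partial_bG)_{b\subset\Lambda}]$ are bounded in $\mathcal H$. Let $\xi$ be a weak limit along a subsequence. We show that $\xi\perp\omega$, that $\xi\perp\mathcal E$, and that $\beta-\xi\in\mathcal E$. The last two properties give $\xi=\psi_\beta$, which proves the proposition.

*Step 1: orthogonality.* We have
$$\langle\xi^K,\omega\rangle=\frac1{2|\Lambda|}\sum_{b\subset\Lambda}\mathbf E_\lambda[r_b\,\partial_bG\,\omega_b].$$
By (12), the contribution of $\mathcal G^c$ is at most $C\max_b\mathbf E_\lambda[r_b\omega_b^21_{\mathcal G^c}]^{1/2}$. By uniform integrability, this vanishes as $K\to\infty$ and then $\delta\to0$.

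On $\mathcal G$, condition on $\alpha$, $n$ and $\eta_{\Lambda^c}$. Closedness gives $F$ with $\omega_b=\partial_bF$ for all $b\subset\Lambda$. By reversibility, the conditional contribution is $\gamma|\Lambda|^{-1}E_\lambda[WF|n]$. Adding a particle at $y$ shows that
$$p_yE_\lambda\big[\eta_x(1-\eta_y)|F(\eta^{xy})-F(\eta)|\big]=q_yE_\lambda\big[\eta_x\eta_y|u(x,y)|\big].$$
Lemma 4 with $B=CK$ therefore bounds the contribution of $\mathcal G$ by $C_\delta\varrho_K(\omega)/\varepsilon^2$, which tends to $0$. Thus $\xi\perp\omega$. The same argument, with the same $G$, applies to $\partial\Gamma_g$, because $\varrho_K(\partial\Gamma_g)=O(1/K)$. Thus $\xi\perp\mathcal E$.

*Step 2: $\beta-\xi\in\mathcal E$.* We cut off by averaging conditional expectations over nested boxes, a device used in [GGM, FGW]. Let $k=\lceil\varepsilon K\rceil$ and
$$W_s=E_\lambda[W|\eta_{\Lambda_s}],\qquad g_K=\frac1{k|\Lambda|}\sum_{K-k<s\le K}W_s.$$
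The function $g_K$ is bounded and local. For $b\subset\Lambda_s$ we have $\partial_bW_s=E_\lambda[\partial_bW|\eta_{\Lambda_s}]$. For the $O(K^{d-1})$ bonds with exactly one endpoint in $\Lambda_s$, we have $|\partial_bW_s|\le CK$. With (12), this shows that $\partial\Gamma_{g_K}$ is bounded in $\mathcal H$.

Test it against a bounded local form $\varphi$ such that $\varphi_b$ vanishes unless $|\alpha|\le R$ on $b$. Such forms, with $R$ arbitrary, are dense. For all but $o(|\Lambda|)$ bonds of $\Lambda$, both $b$ and the support of $\varphi_b$ lie in $\Lambda_{K-k}$. By (12) and Cauchy–Schwarz, the interior bonds therefore contribute $\langle\beta-\xi^K,\varphi\rangle+o(1)$.

If $b\cap\Lambda_s=\{x\}$, then
$$\kappa_bE_\lambda[\varphi_b\,\partial_bW_s]=E_\lambda[Y_bW],\qquad Y_b=\pm\kappa_b\frac{\eta_x-p_x}{p_xq_x}E_\lambda[\varphi_b|\eta_{\Lambda_s}].$$
Each bond occurs in this way for at most one $s$. Given $\alpha$, the $Y_b$ are uniformly bounded, centered, and have a fixed range of dependence. Hence $E_\lambda(\sum Y_b)^2\le CkK^{d-1}$. By (12), the boundary bonds contribute at most
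$$\frac C{k|\Lambda|}(kK^{d-1})^{1/2}(|\Lambda|\varepsilon^2K^2)^{1/2}\le C\sqrt\varepsilon.$$
So $\partial\Gamma_{g_K}$ converges weakly to $\beta-\xi$. ∎

**Corollary 6.** *The form $\psi_\beta-z\sum_l(\sigma\beta)_lV^l$ lies in the closure of $\mathcal Z$.*

*Proof.* For closed $\omega$, apply Proposition 5 to $\omega-s(\omega)$. This gives $\langle\psi_\beta,\omega\rangle=\sigma\beta\cdot s(\omega)$. So the stated form is orthogonal to $\mathcal Z^\perp$. ∎

## 4. The diffusion matrix and the equation

### Proof of part 1

By Lemma 3, $z\langle V^i,\psi_\beta\rangle=\beta_i$. Hence $\psi_\beta\ne0$ for $\beta\neq0$, and $\sigma$ is positive definite. Formula (2) shows that $\beta\cdot\sigma\beta$ is upper semicontinuous in $\lambda$. Corollary 6 gives the dual formula
$$\beta\cdot\sigma(\lambda)\beta=\sup_{\zeta\in\mathcal Z,\ a\in\mathbb R^d}\Big\{2e^{-\lambda}a\cdot\beta-\Big\|\zeta+\sum_la_lV^l\Big\|_\lambda^2\Big\}.$$
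Each expression in braces is continuous in $\lambda$ by Lemma 2. So $\sigma$ is continuous, and $D$ is continuous on $(0,1)$.

The particle–hole map $(\eta,\alpha,\lambda,c)\mapsto(1-\eta,-\alpha,-\lambda,\tilde c)$ preserves all hypotheses, and it preserves $\kappa$. It therefore suffices to treat $\lambda\to+\infty$. In that limit
$$z\chi\to\mathbb Ew_0^{-1},\qquad z\kappa_b=\tilde c_bp_xp_y\uparrow\tilde c_b.$$
Both $\tilde c_b$ and $1/\tilde c_b$ are integrable. Put
$$\Sigma=\inf_U\sum_i\mathbb E[\tilde c_{b_i}(\beta_i+\tau_{e_i}U-U)^2].$$
By Cauchy–Schwarz, $\Sigma\ge\sum_i\beta_i^2/\mathbb E\tilde c_{b_i}^{-1}$. We must show that $z\beta\cdot\sigma\beta\to\Sigma$. Taking $g=U\eta_0$ gives $z\beta\cdot\sigma\beta\le\Sigma$.

For the lower bound, choose $\lambda_n\to\infty$ and $\omega^n=\beta+\partial\Gamma_{g_n}$ with $z_n\|\omega^n\|^2_{\lambda_n}\to\Sigma_-:=\liminf z\beta\cdot\sigma\beta$. Along a subsequence, $(p_0p_{e_i})^{1/2}E_{\lambda_n}\omega_i^n$ converges weakly in $L^2(\tilde c_{b_i}\mathbb P)$ to some $v_i(\alpha)$, and $\sum_i\mathbb E[\tilde c_{b_i}v_i^2]\le\Sigma_-$.

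*The field $v$ is curl-free.* Move one hole around a plaquette. This shows that the signed sum, over its four bonds, of $E_{\lambda_n}[\omega_b^n\mid\text{the other two sites are occupied}]$ vanishes. Where $|\alpha|\le R$ on the plaquette, removing the conditioning changes each term by $o(1)(E_{\lambda_n}(\omega^n_b)^2)^{1/2}$. On that event this error tends to zero in $L^2(\mathbb P)$.

*The field $v$ has mean $\beta$.* In $\beta_i=z_n\langle V^i,\omega^n\rangle$, the term $I=b_i$ of (6) contributes $\mathbb E[p_0p_{e_i}E_{\lambda_n}\omega^n_i]$. This tends to $\mathbb Ev_i$, since $1/\tilde c$ is integrable. By (10), the remaining terms contribute at most $C(\mathbb E\sum_{k\ge2}\Theta_{\lambda_n}([0,ke_i]))^{1/2}$. This tends to zero by dominated convergence.

We finish with the classical truncation argument. Let $U(x)$ be the sum of $v-\beta$ along a path from $0$ to $x$. By Birkhoff's theorem and (C), $U(x)/|x|\to0$ in probability. Let $\mathsf T$ be truncation to $[-\varepsilon K,\varepsilon K]$, and put $U_K=\operatorname{Av}_{x\in\Lambda_K}\mathsf T(-U(x))$. Then
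$$\tau_{e_i}U_K-U_K=\operatorname{Av}_{x\in\Lambda_K}\big[\mathsf T(U(e_i)-U(x))-\mathsf T(-U(x))\big]+O(\varepsilon).$$
The average is dominated by $|U(e_i)|$ and converges in probability to $U(e_i)=v_i-\beta_i$. The bounded function $U_K$ can be approximated boundedly, in probability, by local functions. Letting $K\to\infty$ and then $\varepsilon\to0$ gives $\Sigma\le\sum_i\mathbb E[\tilde c_{b_i}v_i^2]\le\Sigma_-$. ∎

### Uniqueness

The next lemma uses Kruzhkov's doubling of variables, with the matrix square root as in Chen and Perthame [CP].

**Lemma 7.** *Any two weak solutions satisfy $\|\rho_t-\tilde\rho_t\|_{L^1}\le\|\rho_0-\tilde\rho_0\|_{L^1}$.*

*Proof.* Evaluate $\rho$ at $\theta$ and $\tilde\rho$ at $\theta'$. Put $X=\nabla\rho$, $Y=\nabla\tilde\rho$, $D=D(\rho)$ and $\tilde D=D(\tilde\rho)$. Let $k(\theta-\theta')\ge0$ be a smooth mollifier. Let $S$ be a smooth convex approximation of $|\cdot|$, with $S''$ supported in $[-\delta,\delta]$ and of integral 2. The chain rule applies because the time derivatives lie in $L^2(0,T;H^{-1})$. Since $(\nabla_\theta+\nabla_{\theta'})k=0$,
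$$\frac d{dt}\iint kS(\rho-\tilde\rho)=-\iint kS''(\rho-\tilde\rho)(X-Y)\cdot(DX-\tilde DY)\le\iint k\,X\cdot M(\rho,\tilde\rho)Y.$$
Here we discarded the term containing $|D^{1/2}X-\tilde D^{1/2}Y|^2$, and
$$M(a,a')=S''(a-a')\big(D(a)+D(a')-2D(a)^{1/2}D(a')^{1/2}\big).$$
Now $X_iM_{il}Y_l=\partial_{\theta_i}\partial_{\theta'_l}\int_0^\rho\int_0^{\tilde\rho}M_{il}$. After two integrations by parts, the right side is at most $C_k\iint_{[0,1]^2}|M|$. This vanishes as $\delta\to0$, because $D$ is continuous. Finally let $k$ tend to a Dirac mass. ∎

## 5. The limit for regular initial laws

Fix an integer $A\ge1$. In this section the initial laws are $A$-regular and $\pi_0^N\to\rho_0\,d\theta$ in probability, possibly only along a subsequence. We prove convergence to a weak solution.

We apply the ergodic theorem to only countably many functions, none of which depends on the initial laws. So the exceptional set of fields does not depend on them either. Write $\mathsf E$ for expectation over the process.

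### 5.1 A priori bounds and tightness

Let $f_t$ be the density at time $t$ relative to $\mu_0$. Regularity means that $e^{-A}\le f(\eta\cup x)/f(\eta)\le e^A$ for $x\notin\eta$. By reversibility, $f_t(\eta)$ is the mean of $f_0(\eta(t))$ for the process started from $\eta$. The basic coupling therefore shows that **the law is $A$-regular at all times**.

Also $f_0\le e^{AN^d}$. Entropy dissipation and convexity then show that the $A$-regular density $\bar f=T^{-1}\int_0^Tf_t\,dt$ satisfies
$$\mathcal D(\bar f^{1/2})\le CN^{d-2}.\tag{13}$$
For $b$-free $v_b$ and any density $f$, (4) and Cauchy–Schwarz give
$$\Big|\sum_bE_0[fj_bv_b]\Big|\le\Big(2\mathcal D(f^{1/2})\sum_bE_0[fr_bv_b^2]\Big)^{1/2}.\tag{14}$$

For a possibly time-dependent family $v$, put
$$I_t(v)=N^{1-d}\int_0^t\sum_bj_bv_b\,ds,\qquad J_t(v)=N^{-d}\int_0^t\sum_br_bv_b^2\,ds.$$
The Feynman–Kac bound [KL, Appendix 1, §7] states that, in equilibrium,
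$$\log\mathsf E\exp\int_0^TU_s\,ds\le\int_0^T\sup_f\big\{E_0[fU_s]-N^2\mathcal D(f^{1/2})\big\}\,ds.$$
By (14), $\exp\{N^d(I_T(v)-\frac12J_T(v))\}$ thus has equilibrium mean at most 1 when each $v_b$ is $b$-free. Using $f_0\le e^{AN^d}$ and Jensen's inequality, we get for such families
$$\mathsf E\max_{k\le n}\big[I_T(v^k)-\tfrac12J_T(v^k)\big]\le A+N^{-d}\log n.\tag{15}$$
Applying this to $\pm\gamma v1_{[0,t]}$ and optimizing in $\gamma$ gives
$$\mathsf E|I_t(v)|\le C(\mathsf EJ_t(v))^{1/2}.\tag{16}$$

For smooth $H$, put $v^H_{(x,y)}=N(H(y/N)-H(x/N))$. Then
$$\int H\,d\pi_t^N-\int H\,d\pi^N_0=I_t(v^H)+\text{martingale}.\tag{17}$$
The martingale has variance $O(N^{-d})$, because $\operatorname{Av}_b\mathsf Er_b$ is bounded.

The ergodic theorem gives $\max_xe^{|\alpha_x|}=O(N^d)$, so $\max_br_b=O(N^{2d})$. Hence $I_t(v^H)$ varies by $o(1)$ within each cell of a time grid of mesh $N^{-2d-2}$. Apply (15) to $\pm\gamma v^H1_{[s,t]}$, for all grid points with $0\le t-s\le\delta$. Lemma 2 then gives
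$$\limsup_N\mathsf E\sup_{|t-s|\le\delta}|I_t(v^H)-I_s(v^H)|\le A/\gamma+C\gamma\,(C_R\delta+o_R(1)).$$
Let $\delta\to0$, then $R\to\infty$, then $\gamma\to\infty$. This shows that $\pi^N$ is tight, with continuous limit paths. By stochastic domination, every limit has a density $\rho$ with values in $\mathcal I=[m(-A),m(A)]$. Fix a convergent subsequence.

### 5.2 Local equilibrium

Call $\varphi$ *admissible* if it is one of the following:

* a bounded local function;
* the function $h_0$, in some direction;
* $\sum_ir_{b_i}v_i^2$, where $v$ is a bounded local form plus a linear combination of the $V^l$.

Put $\bar\varphi(\rho)=\mathbf E_{\lambda(\rho)}\varphi$ on $\mathcal I$. By Lemma 2 this function is continuous, and we extend it continuously to $[0,1]$. By (9), in every direction $\bar h=\phi$ on $\mathcal I$, where $\phi(\rho)=-e^{-\lambda(\rho)}$.

**Lemma 8.** *For admissible $\varphi$ and continuous $\Psi(s,\theta,\pi)$,*
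$$\int_0^t\operatorname{Av}_x\Psi(s,x/N,\pi_s^N)\,\tau_x\varphi\,ds\ \Longrightarrow\ \int_0^t\!\!\int\Psi(s,\theta,\rho_s)\,\bar\varphi(\rho_s(\theta))\,d\theta\,ds.$$
*The convergence holds jointly with that of $\pi^N$, for any finite number of such expressions. The expectations also converge.*

*Proof.* We prove the one-block and two-block estimates of [GPV]. Write $\varphi^\ell(x)$ and $\eta^\ell(x)$ for the averages of $\tau_y\varphi$ and $\eta_y$ over $y\in x+[0,\ell)^d$. Write $\bar E$ for expectation under $\bar f\mu_0$.

*One block.* Let
$$\Xi_\ell=|\varphi^\ell(0)-\bar\varphi(\eta^\ell(0))|+\sum_i|\eta^\ell(0)-\eta^\ell(-\ell e_i)|.$$
We claim that
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\operatorname{Av}_x\bar E\,\tau_x\Xi_\ell=0.\tag{18}$$
By stochastic domination, $\eta^\ell$ is asymptotically in $\mathcal I$, so the choice of extension of $\bar\varphi$ is irrelevant. By Lemma 2 we may take $\varphi$ bounded and local. We then use $\bar\varphi=\mathbf E_{\lambda(\cdot)}\varphi$ on all of $[0,1]$.

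Consider a translate of $\Lambda_{2\ell}$ on which $|\alpha|\le R$. The dynamics in it is irreducible at each particle number, with rates bounded below. So the marginal of $\bar f\mu_0$ is close in total variation to a mixture of canonical measures: the distance is at most $C_{\ell,R}$ times the square root of that box's share of (13). Letting $N\to\infty$ and then $R\to\infty$ bounds the limsup in (18) by $\mathbb E\max_nE_0[\Xi_\ell\mid n\text{ particles in }\Lambda_{2\ell}]$.

The law of the particle number is log-concave, by Newton's inequalities. So each $n$ is its mode for some $\lambda\in[-\infty,\infty]$, and the canonical measure has density at most $|\Lambda_{2\ell}|+1$ relative to that $\mu_\lambda$. Under $\mu_\lambda$, each average in $\Xi_\ell$ deviates from its mean by a fixed amount with probability at most $2e^{-c\ell^d}$, by the bounded differences inequality. These means converge to their annealed values in $L^1(\mathbb P)$, uniformly in $\lambda$, by the mean ergodic theorem in $C[-\infty,\infty]$. This proves (18).

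*Two blocks.* Fix a direction $i$, a small $\varepsilon$, and $0\le k\le\varepsilon N$. Put $\Phi_x=\bar h(\eta^\ell(x-\ell e_i))$. By (7),
$$\operatorname{Av}_x\Phi_x\big(h^\ell(x)-h^\ell(x+ke_i)\big)=N^{-d}\sum_bj_bv_b,\qquad |v_b|\le CkV_b.$$
Each $v_b$ is $b$-free, because the telescoping segments avoid the box defining $\Phi_x$. By (13), (14) and Lemma 2, the $\bar E$-expectation is $O(\varepsilon)$. By (18) we may replace $h^\ell(x)$ by $\Phi_x$. The left side then becomes $\frac12\operatorname{Av}_x(\Phi_x-\Phi_{x+ke_i})^2$. Since $\phi$ is strictly increasing on $\mathcal I$, combining the $d$ directions gives
$$\lim_{\varepsilon\to0}\limsup_{\ell\to\infty}\limsup_{N\to\infty}\max_{|y|\le\varepsilon N}\operatorname{Av}_x\bar E|\eta^\ell(x)-\eta^\ell(x+y)|=0.$$

The two estimates let us replace $\tau_x\varphi$ by $\bar\varphi((\pi^N*\iota_\varepsilon)(x/N))$, where $\iota_\varepsilon$ is a smooth mollifier. The error vanishes in $L^1$ as $N\to\infty$ and then $\varepsilon\to0$. The resulting expression is a bounded continuous functional of $\pi^N$, and the lemma follows. ∎

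### 5.3 Energy estimate

Let $H_1=0,H_2,\dots$ be a $C^1$-dense sequence of smooth functions of $(s,\theta)$. Apply (15) to $v_b^k=H_k(s,x/N)V_b$ on the bonds of direction $i$. By (7), summation by parts and Lemma 8,
$$\mathsf E\max_{k\le n}\iint\big(\phi(\rho)\,\partial_iH_k-C_AH_k^2\big)\le A\qquad\text{for all }n.$$
Hence $\nabla\phi(\rho)\in L^2$ almost surely. Since $\phi$ is a $C^1$ diffeomorphism on $\mathcal I$, we get $\rho\in L^2(0,T;H^1)$.

### 5.4 Identification of the current

Fix a direction $i$ and $\delta>0$. By Corollary 6, continuity in $\lambda$, and compactness, there is a finite smooth partition of unity $(\vartheta_k)$ on the density axis, with decompositions
$$e_i=\partial\Gamma_{g_k}+[\zeta^k]+\sum_la^k_lV^l+\mathfrak e^k,\qquad[\zeta^k]\in\mathcal Z,\tag{19}$$
such that
$$\|\mathfrak e^k\|_\lambda\le\delta,\qquad|a_l^k-e^\lambda\sigma_{il}(\lambda)|\le\delta\qquad\text{whenever }m(\lambda)\in\mathcal I\cap\operatorname{supp}\vartheta_k.$$
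Equation (19) also defines $\mathfrak e^k$ on the torus. Put
$$\Psi_k(\theta,\pi)=\partial_iH(\theta)\,\vartheta_k\big((\pi*\iota_\varepsilon)(\theta)\big).$$
For fixed $\varepsilon$, this is smooth in $\theta$, and one jump changes it by $O(N^{-d-1})$. For a form $\omega$, let $\Psi_k\omega$ denote the family $\Psi_k(x/N,\pi^N)\,\omega_b$, where $x$ is the first endpoint of $b$.

Call a family $v$ *negligible* if $v_b=O(1/N)$ and a jump across $b$ changes $v_b$ by $O(N^{-d-1})$, uniformly. Then $\mathsf E|I_t(v)|\to0$. Indeed, replacing $v_b$ by the $b$-free function $v_b(\eta^{10})$ costs $O(N^{-d})$, and (16) applies to the result.

The direction-$i$ part of $v^H$ equals $\sum_k\Psi_ke_i$ up to a negligible family. We treat the four terms of (19) in turn.

*Exact terms.* Let $F=N^{-d-1}\sum_x\Psi_k(x/N,\pi^N)\tau_xg_k$. By the product rule, the family $(N^{d+1}\partial_bF)_b$ differs from $\Psi_k\partial\Gamma_{g_k}$ by a negligible family. Moreover, $I_t(N^{d+1}\partial F)=\int_0^tN^2LF\,ds$. This tends to zero in $L^1$, since $F=O(1/N)$ and its Dynkin martingale has variance $O(N^{-d})$.

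*Terms in $\mathcal Z$.* Up to a negligible family, $\Psi_k[\zeta^k]$ equals $v_b=\sum_x\Psi_k(x/N,\pi^N)\tau_x\zeta^k_{b-x}$. For this family $\sum_bj_bv_b=0$ identically.

*Gradient terms.* By (7) and Lemma 8,
$$I_t(\Psi_kV^l)\Longrightarrow\iint\phi(\rho)\,\partial_l\Psi_k=-\iint\Psi_k\,\partial_l\phi(\rho).$$

*Remainders.* Evaluating $\Psi_k$ at $\eta^{10}$ costs $O(N^{-d})$, by Lemma 2. Then (16), Jensen's inequality and Lemma 8 give
$$\limsup_N\mathsf E\Big|I_t\Big(\sum_k\Psi_k\mathfrak e^k\Big)\Big|\le C\Big(\mathsf E\iint\sum_k\vartheta_k(\rho*\iota_\varepsilon)\,\|\mathfrak e^k\|^2_{\lambda(\rho)}\Big)^{1/2}.$$
The limit of the right side as $\varepsilon\to0$ is at most $C\delta$, with $C$ independent of $\delta$.

Insert these four statements into (17) and sum over $i$. Let $N\to\infty$, then $\varepsilon\to0$, then $\delta\to0$ along a sequence. Since $\nabla\phi(\rho)\in L^2$ and
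$$e^{\lambda(\rho)}\sigma(\lambda(\rho))\nabla\phi(\rho)=D(\rho)\nabla\rho,$$
the limit satisfies (3) almost surely. By Lemma 7 it is deterministic and does not depend on the subsequence. As it is continuous in time, the convergence is uniform on $[0,T]$, in probability.

## 6. Arbitrary initial data

By conditioning on the initial state, it suffices to treat deterministic configurations $\eta^N$ whose empirical measures converge to $\rho_0\,d\theta$. Such configurations exist for every measurable $\rho_0$ with values in $[0,1]$.

Let $\eta^{N,A}$ have independent coordinates, with odds $e^Aw_x$ where $\eta_x^N=1$ and odds $e^{-A}w_x$ where $\eta_x^N=0$. Its law is $A$-regular. By the ergodic theorem,
$$\limsup_N\mathsf E\operatorname{Av}_x|\eta_x^{N,A}-\eta_x^N|\le\delta_A:=\mathbb E\frac1{1+e^{A-|\alpha_0|}},$$
and $\delta_A\to0$ as $A\to\infty$.

Any subsequence has a further subsequence along which, for every integer $A$, the empirical measure of $\eta^{N,A}$ converges in probability to some deterministic $\rho_0^A\,d\theta$. Necessarily $\|\rho^A_0-\rho_0\|_{L^1}\le\delta_A$. By §5, the process started from $\eta^{N,A}$ converges to the weak solution $\rho^A$ with initial value $\rho_0^A$.

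By Lemma 7, $\rho^A$ converges in $C([0,T];L^1)$ to some $\rho$. Test the equation for $\rho^A$ with $\log(\rho^A/(1-\rho^A))$. The uniform ellipticity from part 1 gives
$$\iint\frac{|\nabla\rho^A|^2}{\rho^A(1-\rho^A)}\le C,$$
with $C$ independent of $A$. Hence $\nabla\rho^A\to\nabla\rho$ weakly in $L^2$, while $D(\rho^A)\to D(\rho)$ strongly in $L^2$. So $\rho$ is a weak solution with initial value $\rho_0$, and it satisfies the same bound by lower semicontinuity. With Lemma 7, this proves part 2.

Finally, run the processes from $\eta^N$ and $\eta^{N,A}$ under the basic coupling. The number of discrepancies does not increase. Along the chosen subsequence, therefore,
$$\limsup_N\mathsf E\sup_{t\le T}\Big|\int H\,d\pi_t^N-\int H\rho_t\,d\theta\Big|\le2\|H\|_\infty\delta_A.$$
Letting $A\to\infty$ proves part 3. ∎

## References

[BD] R. Bubley, M. Dyer, Path coupling: a technique for proving rapid mixing in Markov chains, *Proc. 38th FOCS* (1997).

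[CP] G.-Q. Chen, B. Perthame, Well-posedness for non-isotropic degenerate parabolic-hyperbolic equations, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 20 (2003).

[F] A. Faggionato, Hydrodynamic limit of simple exclusion processes in symmetric random environments via duality and homogenization, arXiv:2011.11361.

[FM] A. Faggionato, F. Martinelli, Hydrodynamic limit of a disordered lattice gas, *Probab. Theory Related Fields* 127 (2003); arXiv:math/0302123.

[FGW] T. Funaki, C. Gu, H. Wang, Quantitative homogenization and hydrodynamic limit of nongradient exclusion process, *Comm. Pure Appl. Math.* 79 (2026), 1562–1672.

[GGM] A. Giunti, C. Gu, J.-C. Mourrat, Quantitative homogenization of interacting particle systems, *Ann. Probab.* 50 (2022).

[GPV] M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, *Comm. Math. Phys.* 118 (1988), 31–59.

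[KL] C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.

[L] T. M. Liggett, *Interacting Particle Systems*, Springer, 1985.

[MO] M. Mourragui, E. Orlandi, Lattice gas model in random medium and open boundaries: hydrodynamic and relaxation to the steady state, arXiv:0811.2121.

[Q] J. Quastel, Bulk diffusion in a system with site disorder, *Ann. Probab.* 34 (2006), 1990–2036.

[V] S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in *Asymptotic Problems in Probability Theory*, Pitman Res. Notes Math. 283, 1993.
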